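# Sharp bounds in the corona theorem and the problem of ideals for data in any Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex Banach space of dimension at least two, the best constant in the vector-valued corona theorem on the disk is comparable to $\delta^{-2}\log(e/\delta)$, with absolute constants. For Hilbert spaces we compute the best constant exactly, for every $\delta$. It is asymptotic to $2e\,\delta^{-2}\log(1/\delta)$. We also characterize the nondecreasing functions $\varphi$ for which $|h|\le\varphi(\|f\|)$ implies that $\langle f,g\rangle=h$ has a bounded holomorphic solution. In particular, Treil's sufficient condition is necessary. Finally, we characterize the Banach sequence lattices with the corona property.

## 1. Introduction

Let $X$ be a complex Banach space, and let $H^\infty(X)$ be the space of bounded holomorphic maps from the unit disk $\mathbb D$ to $X$. We write $\langle x,\lambda\rangle=\lambda(x)$ for $x\in X$ and $\lambda\in X^*$, and $m$ for normalized Lebesgue measure on $\mathbb T=\partial\mathbb D$.

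For $f\in H^\infty(X)$ and $h\in H^\infty$, a *solution* for $(f,h)$ is a function $g\in H^\infty(X^*)$ with $\langle f,g\rangle=h$ on $\mathbb D$. For $0<\delta<1$, let $C_X(\delta)$ be the infimum of all $K$ such that $(f,1)$ has a solution of norm at most $K$ whenever $\delta\le\|f(z)\|\le1$ on $\mathbb D$.

A *gauge* is a nondecreasing function $\varphi:[0,1]\to[0,\infty)$ with $\varphi(0)=0$. We call $(f,h)$ *$\varphi$-data* if
$$\|f(z)\|\le1,\qquad |h(z)|\le\varphi(\|f(z)\|)\qquad(z\in\mathbb D).$$
Let $K_X(\varphi)\in[0,\infty]$ be the infimum of all $K$ such that all $\varphi$-data have a solution of norm at most $K$. The *problem of ideals* asks for which gauges all data have a solution.

Note that $C_X(\delta)=K_X(\mathbf 1_{[\delta,1]})$. Indeed, for this gauge either $h\equiv0$, or $\|f\|\ge\delta$ everywhere and a solution for $(f,1)$ can be multiplied by $h$.

### Previous results

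To my knowledge, the best previous results extending Carleson's corona theorem [3] are the following.

**Hilbert spaces.** Uchiyama [15] proved $C_{\ell^2}(\delta)=O(\delta^{-2}\log(1/\delta))$. Treil and Wick [14] obtained the explicit bound $\delta^{-1}+8.39\,\delta^{-2}\log\delta^{-2}$ for $\delta^2\le1/e$. The best lower bound was $c\,\delta^{-2}\log\log(1/\delta)$, due to Treil [12], who improved Tolokonnikov's $c\,\delta^{-2}$.

**Sequence lattices.** Let $E$ be a Banach lattice (ideal space) of sequences on $\mathbb Z$, with order dual $E'$. It has the *corona property* if, for each $\delta$, the corona problem has solutions in $H^\infty(E')$ with a uniform bound. Uchiyama [15] proved this for $\ell^\infty$, with a bound of the form $c_1\delta^{-c_2}$. After the work in [5, 6], Rutsky [9] proved it for every $E$ with order continuous norm, again with a bound $c_1\delta^{-c_2}$. He left open whether order continuity can be weakened, and noted that sharp estimates for $\ell^p$, $p\ne2$, were lacking. By embedding a separable subspace in $\ell^\infty$, Uchiyama's theorem also gives $C_X(\delta)\le c_1\delta^{-c_2}$ for every $X$.

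**Ideals.** Improving results of Lin, Cegrell and Pau, Treil [13] solved the problem in Hilbert space for
$$\varphi(s)=s^2\psi(\log s^{-2}),\qquad \psi\ge0\text{ bounded and nonincreasing},\tag{1}$$
provided that $\int_0^\infty\psi<\infty$. He had shown in [12] that $\varphi(s)=s^2$ fails, using his $\log\log$ lower bound. In [13] he suggested that the critical exponent for $s^2/\log^\alpha(e/s)$ is $\alpha=1$, and proved that it is at most $1$. Sufficient conditions were transferred to various lattice norms by Zlotnikov [17], Kislyakov and Skvortsov [7], and Skvortsov [10].

### New results

For a gauge $\varphi$, put
$$M(r)=\sup_{0<s\le r}\frac{\varphi(s)}{s^2},\qquad \Lambda(\varphi)=M(1)+\int_0^1M(r)\,\frac{dr}r\in[0,\infty].$$

**Theorem A.** *For every complex Banach space $X$ and every gauge $\varphi$,*
$$K_X(\varphi)\le(2e^2+e)\,\Lambda(\varphi).$$
*If $\dim X\ge2$, then $K_X(\varphi)\ge10^{-4}\Lambda(\varphi)$. If moreover $\Lambda(\varphi)=\infty$, there are $\varphi$-data with no solution at all.*

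*In particular, if $\dim X\ge 2$ and $0<\delta<1$, then*
$$\frac{10^{-4}}{\delta^2}\log\frac e\delta\ \le\ C_X(\delta)\ \le\ \frac{18}{\delta^2}\log\frac e\delta .$$

For the gauges (1) we have $\Lambda(\varphi)=\psi(0)+\frac12\int_0^\infty\psi$. Thus Treil's condition is sufficient in every Banach space, and it is necessary already for two generators. For example, the gauge $s^2/\log(e/s)$ fails.

**Theorem B.** *Let $0<\delta<1$, and let $T=T(\delta)>1$ be the unique solution of*
$$\cosh T+\frac{\sinh T}{T}=\frac e{\delta^2}.$$
*For every complex Hilbert space $\mathcal H$ of dimension at least two,*
$$C_{\mathcal H}(\delta)=\Gamma(\delta):=\sqrt{1+(T^2-1)\cosh^2T}.$$
*Consequently $C_{\mathcal H}(\delta)\sim2e\,\delta^{-2}\log(1/\delta)$ as $\delta\to0$.*

The left side of the equation for $T$ increases from $e$ to $\infty$ on $[1,\infty)$, so $T$ and $\Gamma$ are well defined and continuous. The asymptotic formula follows from $T\sim2\log(1/\delta)$ and $\cosh T\sim e\delta^{-2}$.

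For a nonzero Banach lattice $E$ on $\mathbb Z$, put
$$\kappa(E)=\inf_{\|x\|_E=1}\ \sup_{I\subset\mathbb Z\text{ finite}}\|x\mathbf 1_I\|_E .$$

**Theorem C.** *$E$ has the corona property if and only if $\kappa=\kappa(E)>0$. In that case, if $\Lambda(\varphi)<\infty$, all $\varphi$-data have a solution $g\in H^\infty(E')$ with*
$$\|g\|_\infty\le18\,\kappa^{-2}\log(e/\kappa)\,\Lambda(\varphi).$$

If $E$ has order continuous norm, or if it has the Fatou property, then $\kappa(E)=1$. The corona bound is then $18\,\delta^{-2}\log(e/\delta)$. By Theorem A, this order is optimal for each such $E$ of dimension at least two.

### Methods

The upper bounds follow from duality and the construction of one subharmonic function. In Section 3 we change the linear functional once it stops being almost norming. This is a deterministic counterpart of the stopping times in Varopoulos's probabilistic proof of the corona theorem [16]. The logarithmically convex weight is an idea from Uchiyama's lemma and from the correcting factors of Treil and Nazarov in [13]. Plurisubharmonicity was used in the corona problem by Berndtsson and Ransford [1] and by Słodkowski [11].

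The lower bounds follow the principle, familiar from Burkholder's method, that an inequality forces the existence of a special function. We obtain this function from Poletsky's theorem on analytic discs. That theorem and Nersesyan's approximation theorem, both stated below, are the only results we use beyond standard function theory and functional analysis.

## 2. Compactness and duality

Recall that a bounded, weak\* holomorphic map into $X^*$ is holomorphic.

**Lemma 1.** *Let $(f_n,h_n)$ and $(f,h)$ be bounded holomorphic pairs with $(f_n,h_n)\to(f,h)$ in norm at each point of $\mathbb D$. If each $(f_n,h_n)$ has a solution of norm at most $K$, then so does $(f,h)$.*

*Proof.* Let $g(z)$ be the weak\* limit of the solutions $g_n(z)$ along a fixed free ultrafilter. By Montel's theorem, $g$ is weak\* holomorphic. Also $\|g\|_\infty\le K$. Since $|\langle f(z)-f_n(z),g_n(z)\rangle|\le K\|f(z)-f_n(z)\|\to0$, we get $\langle f,g\rangle=h$. ∎

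In proving upper bounds we may therefore replace $(f,h)$ by $(f(rz),h(rz))$, along any sequence $r\uparrow1$.

**Lemma 2.** *Let $f$ and $h$ be holomorphic near $\overline{\mathbb D}$. Suppose that*
$$\operatorname{Re}\int_{\mathbb T}uh\,dm\le K\int_{\mathbb T}\|\xi+uf\|\,dm\tag{2}$$
*for all $u\in C(\mathbb T)$ and all $X$-valued polynomials $\xi$ with $\xi(0)=0$. Then $(f,h)$ has a solution of norm at most $K$.*

*Proof.* Multiplying $(u,\xi)$ by a unimodular constant, we may replace the real part in (2) by the modulus. So $\ell(\xi+uf)=\int uh\,dm$ is a well-defined linear functional, of norm at most $K$ for the $L^1$ norm. Extend it to $C(\mathbb T;X)$ by the Hahn–Banach theorem, with the same bound.

For each $x\in X$ there is a unique $g_x\in L^\infty$ such that $\ell(ux)=\int ug_x\,dm$ for all $u\in C(\mathbb T)$. It is linear in $x$, and $\|g_x\|_\infty\le K\|x\|$. Since $\ell(z^nx)=0$ for $n\ge1$, we have $g_x\in H^\infty$. Thus $\langle x,g(z)\rangle=g_x(z)$ defines $g\in H^\infty(X^*)$ with $\|g\|_\infty\le K$.

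Write $f=\sum z^nx_n$, where $\sum\|x_n\|<\infty$. Then
$$\int uh\,dm=\ell(uf)=\int u\sum_n z^ng_{x_n}\,dm$$
for all $u$. Hence $h=\sum z^ng_{x_n}=\langle f,g\rangle$. ∎

## 3. The upper bound in Theorem A

We may assume that $0<\Lambda=\Lambda(\varphi)<\infty$ and $f\not\equiv0$. After a dilation, $f$ and $h$ are holomorphic near $\overline{\mathbb D}$, the inequalities defining $\varphi$-data hold on $\overline{\mathbb D}$, and the zeros of $f$ in $\overline{\mathbb D}$ form a finite set $Z\subset\mathbb D$. We verify (2).

**Step 1: a weight.** Set $M(r)=M(1)$ for $r>1$. For $s>0$ define
$$I(s)=\int_0^{es}M(r)\,\frac{dr}r,\qquad \Theta(s)=2e\Lambda\exp\big(I(s)/\Lambda\big).$$
Then $\Theta$ is nondecreasing and $\Theta(1)=2e^2\Lambda$. Since $M$ is nondecreasing, $\log\Theta(e^t)$ is convex in $t$. Also, for $0<s\le1$,
$$\Theta(s)-\Theta(s/e)\ge2e\big(I(s)-I(s/e)\big)\ge2eM(s)\ge 2e\,\varphi(s)/s^2.\tag{3}$$

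**Step 2: comparing functionals.** Fix $u$ and $\xi$ as in Lemma 2, and put $\eta=\xi+uf$ on $\mathbb T$. Fix $\varepsilon>0$. Let $w$ be the positive continuous function on $\overline{\mathbb D}$ such that $\log w$ is harmonic in $\mathbb D$ and $w=\|\eta\|+\varepsilon$ on $\mathbb T$.

Let $\lambda,\mu$ lie in the closed unit ball of $X^*$. On $\mathbb T$, the holomorphic function $\lambda(\xi)\mu(f)-\mu(\xi)\lambda(f)$ equals $\lambda(\eta)\mu(f)-\mu(\eta)\lambda(f)$. Its modulus is therefore at most $2w$ on $\mathbb T$, and hence on $\overline{\mathbb D}$. So the functions $R_\lambda=h\,\lambda(\xi)/\lambda(f)$ satisfy
$$|R_\lambda-R_\mu|\le\frac{2|h|\,w}{|\lambda(f)|\,|\mu(f)|}\tag{4}$$
wherever both are defined.

**Step 3: a subharmonic function.** Put
$$V_\lambda=\operatorname{Re}R_\lambda+w\,\Theta(|\lambda(f)|).$$
This function is subharmonic on $\{z\in\mathbb D:\lambda(f(z))\ne0\}$. Indeed, the first term is harmonic. The logarithm of the second is $\log w$ plus a convex function of the harmonic function $\log|\lambda(f)|$.

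For $z\in\overline{\mathbb D}\setminus Z$ define
$$V(z)=\max\big\{V_\lambda(z):\ \|\lambda\|\le1,\ \ |\lambda(f(z))|\ge\|f(z)\|/e\big\}.$$
The unit ball of $X^*$ is weak\* compact. The admissible pairs $(z,\lambda)$ form a closed subset of its product with $\overline{\mathbb D}\setminus Z$, and $V_\lambda(z)$ is jointly continuous on this subset. So the maximum is attained, and $V$ is upper semicontinuous.

Let $z_0\in\mathbb D\setminus Z$ and $s=\|f(z_0)\|$. We claim that some maximizer at $z_0$ satisfies the strict inequality $|\lambda(f(z_0))|>s/e$. Suppose that $\lambda$ is a maximizer with $|\lambda(f(z_0))|=s/e$. Choose $\mu$ of norm one with $\mu(f(z_0))=s$. By (4) and (3),
$$V_\mu(z_0)-V_\lambda(z_0)\ge w(z_0)\Big(\Theta(s)-\Theta(s/e)-\frac{2e\,\varphi(s)}{s^2}\Big)\ge0 .$$
So $\mu$ is also a maximizer, which proves the claim.

A maximizer $\lambda$ satisfying the strict inequality remains admissible near $z_0$. Thus $V\ge V_\lambda$ near $z_0$, with equality at $z_0$. It follows that $V$ satisfies the submean inequality on small circles about $z_0$. Hence $V$ is subharmonic in $\mathbb D\setminus Z$.

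**Step 4: conclusion.** For admissible $\lambda$ we have $|h/\lambda(f)|\le eM(1)\|f\|\le e\Lambda$. Thus $V$ is bounded and $V\ge-e\Lambda\|\xi\|$. So $V$ extends subharmonically across the finite set $Z$, and $V(0)\ge0$ because $\xi(0)=0$.

On $\mathbb T$ we have $R_\lambda=-uh+h\lambda(\eta)/\lambda(f)$, and therefore
$$V\le-\operatorname{Re}(uh)+e\Lambda\|\eta\|+2e^2\Lambda(\|\eta\|+\varepsilon).$$
By the maximum principle, the mean of the right side over $\mathbb T$ is at least $V(0)\ge0$. Letting $\varepsilon\to0$ gives (2) with $K=(2e^2+e)\Lambda$. ∎

## 4. The upper bound in Theorem B

In a Hilbert space we write $|x|$ for the norm and $(x,y)$ for the inner product, which is linear in $x$. The exterior square is normalized by
$$(x\wedge y,x'\wedge y')=(x,x')(y,y')-(x,y')(y,x').$$
In particular, $|x\wedge y|^2+|(x,y)|^2=|x|^2|y|^2$.

Fix $0<\rho<1$. Put $T=T(\rho)$ and $\sigma=1/T$. For $s\in\mathbb R$ let
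$$D(s)=\cosh s+\sigma\sinh s,\qquad r(s)=\rho\sqrt{e^{-\sigma s}D(s)}.\tag{5}$$
Then
$$r(0)=\rho,\qquad r(T)=1,\qquad \frac d{ds}\log r(s)^2=\frac{(1-\sigma^2)\sinh s}{D(s)}.\tag{6}$$
Define a smooth function $\beta$ on $(\log\rho^2,\infty)$ by
$$e^{\beta(q)+q}=\sqrt{T^2-1}\,\cosh s\qquad\text{when }q=\log r(s)^2,\ s>0 .$$
With $\tau=\tanh s$, we have $ds/dq=(1+\sigma\tau)/((1-\sigma^2)\tau)$. Hence
$$1+\beta'=\frac{1+\sigma\tau}{1-\sigma^2},\qquad \beta'=\frac{\sigma(\sigma+\tau)}{1-\sigma^2}>0,\qquad \beta''=\frac{\sigma(1-\tau^2)(1+\sigma\tau)}{(1-\sigma^2)^2\,\tau}>0 .$$
Substitution gives
$$A:=1+\frac{(1+\beta')^2}{\beta''}=\frac{\sigma+\tau}{\sigma(1-\tau^2)}=\beta'e^{2\beta+2q}.\tag{7}$$

Now take $\rho<\delta$. Let $f$ be holomorphic near $\overline{\mathbb D}$ with $\delta\le|f|\le1$, and let $u,\xi$ be as in Lemma 2. Put
$$q=\log|f|^2,\qquad \Xi=f\wedge\xi,\qquad R=\frac{(\xi,f)}{|f|^2},\qquad S=|\Xi|\,e^{\beta(q)} .$$

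**Claim.** *The function $V=\operatorname{Re}R+S$ is subharmonic in $\mathbb D$.*

*Proof.* Let $a=\partial q$ and $b=|f\wedge f'|/|f|^2$, so that $\partial\bar\partial q=b^2$. Direct differentiation gives
$$\bar\partial R=e^{-2q}(\Xi,f\wedge f'),\qquad \partial\bar\partial R=e^{-2q}(\Xi'-2a\Xi,\ f\wedge f').$$
If $\Xi\equiv0$, then $V$ is harmonic. Otherwise $\Xi$ has finitely many zeros in $\mathbb D$. Since $V$ is continuous, it suffices to work away from them.

Write $\Xi'=c\,\Xi+\Xi_\perp$ with $\Xi_\perp\perp\Xi$, and put $d=|\Xi_\perp|/|\Xi|$. Then $\partial\log|\Xi|=c/2$ and $\partial\bar\partial\log|\Xi|=d^2/2$. Hence
$$\partial\bar\partial S=S\,(Q+\beta'b^2),\qquad\text{where}\quad Q=\Big|\frac c2+\beta'a\Big|^2+\beta''|a|^2+\frac{d^2}2 .$$
Apply the Cauchy–Schwarz inequality to $c/2-a=(c/2+\beta'a)-(1+\beta')a$. Since $A\ge1$, we obtain
$$|\Xi'-2a\Xi|^2=|\Xi|^2\big(|c-2a|^2+d^2\big)\le4AQ\,|\Xi|^2 .$$
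By (7),
$$|\partial\bar\partial R|\le2e^{-q}\,b\,|\Xi|\sqrt{AQ}=2S\,b\sqrt{\beta'Q}\le S(Q+\beta'b^2)=\partial\bar\partial S .$$
This proves the claim. ∎

On $\mathbb T$, put $\eta=\xi+uf$. Since $|(\eta,f)|^2+|f\wedge\eta|^2=e^q|\eta|^2$, the Cauchy–Schwarz inequality gives
$$V+\operatorname{Re}u=e^{-q}\operatorname{Re}(\eta,f)+e^{\beta}|f\wedge\eta|\le|\eta|\sqrt{e^{-q}+e^{q+2\beta(q)}} .$$
The expression under the root has derivative $e^{-q}\big((1+2\beta')e^{2\beta+2q}-1\big)$ in $q$, which is positive by (7). Since $q\le0$, the expression is at most its value at $q=0$, namely $1+(T^2-1)\cosh^2T=\Gamma(\rho)^2$.

Now $0=V(0)\le\int V\,dm$ gives (2) with $h=1$ and $K=\Gamma(\rho)$. Lemmas 1 and 2 yield $C_{\mathcal H}(\delta)\le\Gamma(\rho)$. Letting $\rho\uparrow\delta$ gives $C_{\mathcal H}(\delta)\le\Gamma(\delta)$. ∎

## 5. Every estimate produces a plurisubharmonic function

A *disc in* an open set $\Omega\subset\mathbb C^n$ is a map $\gamma$, holomorphic near $\overline{\mathbb D}$, with $\gamma(\overline{\mathbb D})\subset\Omega$.

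**Poletsky's theorem** ([8]; see also Bu and Schachermayer [2]). *Let $\Omega\subset\mathbb C^n$ be a connected open set and let $v:\Omega\to\mathbb R$ be upper semicontinuous. Then*
$$\hat v(p)=\inf\Big\{\int_{\mathbb T}v\circ\gamma\,dm:\ \gamma\text{ a disc in }\Omega,\ \gamma(0)=p\Big\}$$
*is plurisubharmonic or identically $-\infty$.*

No pseudoconvexity of $\Omega$ is required.

Give $\mathbb C^2$ the Euclidean norm. For a gauge $\varphi$, let $\varphi_-(r)=\sup_{s<r}\varphi(s)$ and
$$\Omega_\varphi=\{(x,y)\in\mathbb C^2\times\mathbb C:\ 0<|x|<1,\ |y|<\varphi_-(|x|)\}.$$
This set is open because $\varphi_-$ is lower semicontinuous. If it is nonempty, it is connected, since it deformation retracts onto a spherical shell in $\{y=0\}$. Consider the hypothesis

> $\mathrm P(\varphi,K)$: every disc $(f,h)$ in $\Omega_\varphi$ has a solution of norm at most $K$.

**Lemma 3.** *Assume $\mathrm P(\varphi,K)$. There is a function $B(r,y)$, defined for $0<r<1$ and $0\le y<\varphi_-(r)$, with the following properties.*

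1. $0\le B(r,y)\le r^{-1}\sqrt{K^2-y^2/r^2}$.
2. *The function*
$$U(x,y,\xi)=\operatorname{Re}\frac{y\,(\xi,x)}{|x|^2}+|x\wedge\xi|\,B(|x|,|y|)$$
*is plurisubharmonic on $\Omega_\varphi\times\mathbb C^2$.*
3. *$B$ is convex in $\log r$ and nondecreasing in $y$.*

*Proof.* Constant discs show that $|y|\le K|x|$ on $\Omega_\varphi$. On $\Omega_\varphi\times\mathbb C^2$ define the continuous functions
$$v_0=\operatorname{Re}\frac{y\,(\xi,x)}{|x|^2},\qquad v=v_0+\frac{|x\wedge\xi|}{|x|}\sqrt{K^2-\frac{|y|^2}{|x|^2}} .$$
If a linear functional $\lambda$ satisfies $\|\lambda\|\le K$ and $\lambda(x)=y$, then $\operatorname{Re}\lambda(\xi)\le v(x,y,\xi)$. To see this, split $\xi$ into its components parallel and orthogonal to $x$.

Let $(f,h,\xi)$ be a disc in $\Omega_\varphi\times\mathbb C^2$ with $\xi(0)=0$. Let $g$ be a solution for $(f,h)$ of norm at most $K$. Using the boundary values of $g$, we get
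$$\int v(f,h,\xi)\,dm\ge\operatorname{Re}\int\langle\xi,g\rangle\,dm=0 .$$
Since $\hat v\le v$, it follows that $\hat v(x,y,0)=0$. By Poletsky's theorem, $\hat v$ is plurisubharmonic.

The following linear automorphisms of $\Omega_\varphi\times\mathbb C^2$ carry discs to discs.

- The map $(x,y,\xi)\mapsto(Lx,y,L\xi)$, with $L$ unitary, preserves $v$ and $v_0$.
- The map $(x,y,\xi)\mapsto(x,\omega y,\bar\omega\xi)$, with $|\omega|=1$, preserves $v$ and $v_0$.
- The map $(x,y,\xi)\mapsto(x,y,t\xi)$, with $t>0$, multiplies $v$ and $v_0$ by $t$.
- The map $(x,y,\xi)\mapsto(x,y,\xi+cx)$, with $c\in\mathbb C$, adds $\operatorname{Re}(cy)$ to $v$ and $v_0$.

The envelope $\hat v$ transforms in the same way. For the last map this uses the mean value property of $\operatorname{Re}(ch)$.

With these maps we can make $y\ge0$, then make $\xi\perp x$, and then move $x$ to $(|x|,0)$ and $\xi$ to $(0,|x\wedge\xi|/|x|)$. Hence, for $x\wedge\xi\ne0$,
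$$\hat v-v_0=|x\wedge\xi|\,B(|x|,|y|),\qquad\text{where}\quad B(r,y):=\hat v\big((r,0),\,y,\,(0,1/r)\big),$$
and $\hat v=v_0$ when $x\wedge\xi=0$.

The submean inequality for $\zeta\mapsto\hat v((r,0),y,(0,\zeta/r))$ at $\zeta=0$ gives $B\ge0$. The inequality $\hat v\le v$ gives the upper bound for $B$. This proves (1) and (2), with $U=\hat v$.

Finally, the functions
$$B(|\zeta|,y)=U\big((\zeta,0),y,(0,1/\zeta)\big),\qquad B(r,|\zeta|)=U\big((r,0),\zeta,(0,1/r)\big)$$
are radial and subharmonic in $\zeta$, on an annulus and on a disk respectively. This gives the third property. ∎

## 6. The lower bound in Theorem B

Let $K>C_{\mathcal H}(\delta)$ and $\varphi=\mathbf 1_{[\delta,1]}$. Restricting solutions to a two-dimensional subspace of $\mathcal H$ shows that $\mathrm P(\varphi,K)$ holds. Lemma 3 gives $B(r,y)$ for $\delta<r<1$ and $0\le y<1$.

Fix $0<y<1$ and $\delta<\rho<1$, and let $T,\sigma,D(s),r(s)$ be as in (5). Define holomorphic maps
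$$x(\zeta)=\rho\left(\sqrt{\tfrac{1+\sigma}2}\,e^{(1-\sigma)\zeta/2},\ \sqrt{\tfrac{1-\sigma}2}\,e^{-(1+\sigma)\zeta/2}\right),\qquad \xi(\zeta)=\big(x_1(\zeta),-x_2(\zeta)\big).$$
With $s=\operatorname{Re}\zeta$, we have
$$|x|=r(s),\qquad \frac{(\xi,x)}{|x|^2}=\frac{D'(s)}{D(s)},\qquad |x\wedge\xi|=\rho^2\sqrt{1-\sigma^2}\,e^{-\sigma s}.$$
By (6), there is $\varepsilon>0$ such that $\rho\le r(s)<1$ for $-\varepsilon<s<T$. On this strip, $U(x(\zeta),y,\xi(\zeta))$ is subharmonic and depends only on $s$. Hence
$$\Phi(s)=y\,\frac{D'(s)}{D(s)}+\rho^2\sqrt{1-\sigma^2}\,e^{-\sigma s}B(r(s),y)$$
is convex on $(-\varepsilon,T)$.

By Lemma 3, $B(\cdot,y)$ is locally Lipschitz. Since $r(s)=\rho+O(s^2)$, the function $B(r(s),y)$ has derivative zero at $s=0$. The function $D'/D$ has value $\sigma$ and derivative $1-\sigma^2$ there. The convex function $\Phi$ lies above its tangent line at $0$, so
$$\Phi(s)\ge y\big(\sigma+(1-\sigma^2)s\big)+\rho^2\sqrt{1-\sigma^2}\,B(\rho,y)\,(1-\sigma s).$$

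Let $s\uparrow T$. Since $\sigma T=1$, the right side tends to $yT$. On the left side use the upper bound for $B$, together with $r(T)=1$ and $\rho^2/e=1/D(T)$. This gives
$$y\,D'(T)+\sqrt{1-\sigma^2}\,\sqrt{K^2-y^2}\ \ge\ yT\,D(T).$$
Now $TD(T)-D'(T)=T(1-\sigma^2)\cosh T$. Therefore
$$\sqrt{K^2-y^2}\ge y\sqrt{T^2-1}\,\cosh T,$$
that is, $K\ge y\,\Gamma(\rho)$. Letting $y\uparrow1$ and $\rho\downarrow\delta$ completes the proof of Theorem B. ∎

## 7. The lower bound in Theorem A

### 7.1. A dyadic estimate

For a gauge $\varphi$ and $n\ge0$, put $a_n=4^n\varphi(2^{-n})$ and $a_n^*=\sup_{k\ge n}a_k$.

**Lemma 4.** *If $\mathrm P(\varphi,K)$ holds, then $\sum_{n\ge4}a_n^*\le32K$.*

*Proof.* We may assume $\varphi(2^{-4})>0$, since otherwise the sum is zero. Let $B$ be given by Lemma 3. Let $0<r<1/2$ and $0\le y<\varphi_-(r)$. The function
$$U\big((r,r\zeta),\,y,\,(0,1/r)\big)=\frac{y\operatorname{Re}\zeta}{r^2(1+|\zeta|^2)}+B\big(r\sqrt{1+|\zeta|^2},\,y\big)$$
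is subharmonic near $\{|\zeta|\le\sqrt3\}$. On $|\zeta|=\sqrt3$ it equals the harmonic function $y\operatorname{Re}\zeta/(4r^2)+B(2r,y)$. Comparing the two functions at $\zeta=1$ gives
$$B(2r,y)-B(\sqrt2\,r,y)\ge\frac y{4r^2}.$$
By convexity in the logarithm of the first variable,
$$B(2t,y)-B(t,y)\ge\frac y{2r^2}\qquad\text{whenever }2r\le t<\tfrac12.\tag{8}$$

Fix $N\ge4$ with $\varphi(2^{-N})>0$. For $3\le k\le N$ put $y_k=\varphi(2^{-k})/2$, so that $y_k<\varphi_-(2^{1-k})$. For $3\le n\le N$, let $k(n)$ be the least index maximizing $a_k$ over $n\le k\le N$. Then $k(n)$ is nondecreasing in $n$, so $y_{k(n-1)}\ge y_{k(n)}$.

Set $b_n=B(2^{2-n},y_{k(n)})$. For $4\le n\le N$, use monotonicity in $y$, and then (8) with $r=2^{1-k(n)}$ and $t=2^{2-n}$. We get
$$b_{n-1}\ge B(2^{3-n},y_{k(n)})\ge b_n+\frac{a_{k(n)}}{16}.$$
Since $b_3\le2K$ and $b_N\ge0$, summation gives
$$\sum_{n=4}^N\ \max_{n\le k\le N}a_k\le32K .$$
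Take the largest possible $N$ if there is one, and otherwise let $N\to\infty$. ∎

Now let $\tilde\varphi(r)=\varphi(r/2)$. We claim that
$$\mathrm P(\tilde\varphi,K)\ \text{ and }\ K\ge\varphi(1)\quad\Longrightarrow\quad\Lambda(\varphi)\le10^4K.\tag{9}$$
The sequence associated with $\tilde\varphi$ is $a_{n+1}/4$, so Lemma 4 gives $\sum_{n\ge5}a_n^*\le128K$. For $0\le n\le4$ we have $a_n^*\le\max(a_5^*,256\varphi(1))\le256K$. Thus $\sum_{n\ge0}a_n^*\le1408K$. Also $M(r)\le4a_n^*$ for $r\le2^{-n}$. Hence
$$\Lambda(\varphi)\le4a_0^*+4\log2\sum_{n\ge0}a_n^*\le7\cdot1408K,$$
which proves (9).

Let $\dim X\ge2$. Take an Auerbach basis $e_1,e_2$ of a two-dimensional subspace, and put $Jx=(x_1e_1+x_2e_2)/\sqrt2$ for $x\in\mathbb C^2$. Then
$$|x|/2\le\|Jx\|\le|x|.$$
If $(f,h):\mathbb D\to\Omega_{\tilde\varphi}$ is holomorphic, then $(Jf,h)$ are $\varphi$-data in $X$. A solution $g$ for $(Jf,h)$ gives the solution $J^*g$ for $(f,h)$, of no larger norm.

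So every $K>K_X(\varphi)$ satisfies $\mathrm P(\tilde\varphi,K)$. Constant data show that also $K\ge\varphi(1)$. By (9), $K_X(\varphi)\ge10^{-4}\Lambda(\varphi)$.

### 7.2. Data with no solution

We use the sufficiency part of Nersesyan's theorem on Carleman approximation; see [4, Chapter IV, §3].

**Nersesyan's theorem.** *Let $S\subsetneq\mathbb C$ be closed. Suppose that its complement in the Riemann sphere is connected and is locally connected at $\infty$. Suppose also that, for each compact set, the components of the interior of $S$ meeting it have bounded union. Let $\gamma$ be continuous on $S$ and holomorphic in its interior, and let $\varepsilon:S\to(0,\infty)$ be continuous. Then there is an entire function $G$ with $|G-\gamma|<\varepsilon$ on $S$.*

Let $\Lambda(\varphi)=\infty$, and write $\Omega=\Omega_{\tilde\varphi}$. By (9), $\mathrm P(\tilde\varphi,K)$ fails for every $K$. So for each $n\ge1$ there is a disc $\gamma_n$ in $\Omega$ with no solution of norm at most $n$. By Lemma 1, there is $\varepsilon_n>0$ such that the same is true of every holomorphic pair within $\varepsilon_n$ of $\gamma_n$ on $\mathbb D$.

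The set
$$S=\mathbb R\cup\bigcup_{n\ge1}(3n+\overline{\mathbb D})$$
satisfies the hypotheses of Nersesyan's theorem. Since $\Omega$ is open and connected, there is a continuous map $\gamma:S\to\Omega$ with $\gamma(3n+z)=\gamma_n(z)$ for $|z|\le1$. Apply the theorem to each coordinate. We obtain an entire map $G:\mathbb C\to\mathbb C^3$ with $G(S)\subset\Omega$ and $|G-\gamma|<\varepsilon_n$ on $3n+\overline{\mathbb D}$.

Write $S=\{a+ib:|b|\le p(a)\}$, where $p:\mathbb R\to[0,1]$ is continuous. Since $G^{-1}(\Omega)$ is an open neighborhood of $S$, there is a continuous function $p_1$ with $p<p_1\le2$ such that
$$W=\{a+ib:|b|<p_1(a)\}\subset G^{-1}(\Omega).$$
The domain $W$ is simply connected and is not $\mathbb C$. Let $\chi:\mathbb D\to W$ be a Riemann map, and put $(f,h)=G\circ\chi$.

Suppose that $(f,h)$ has a solution $g$. For $n\ge\|g\|_\infty$, the function $g(\chi^{-1}(3n+z))$ is a solution for $G(3n+z)$ of norm at most $n$. This contradicts the choice of $\varepsilon_n$. Hence the $\varphi$-data $(Jf,h)$ have no solution. Theorem A is proved. ∎

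## 8. Proof of Theorem C

We discard any coordinates on which all elements of $E$ vanish. Then $E'$ is a Banach space, contained isometrically in $E^*$.

**Necessity.** Suppose that $E$ has the corona property, with bound $C$ for some $\delta$. Let $\|x\|_E=1$, and let $g\in H^\infty(E')$ solve the corona problem for the constant function $x$, with $\|g\|_\infty\le C$. Then
$$1=\sum_jx_jg_j(0)=\lim_{n\to\infty}\langle x\mathbf 1_{[-n,n]},g(0)\rangle\le C\sup_{I\text{ finite}}\|x\mathbf 1_I\|_E .$$
So $\kappa(E)\ge1/C$.

**Sufficiency.** Let $0<\kappa_1<\kappa_2<\kappa$, and let $(f,h)$ be $\varphi$-data with $f\not\equiv0$. Let $\mathcal F$ be the set of finitely supported sequences in the unit ball of $E'$. By the Hahn–Banach theorem,
$$\sup_{\lambda\in\mathcal F}|\langle x,\lambda\rangle|=\sup_{I\text{ finite}}\|x\mathbf 1_I\|_E\ge\kappa\|x\|_E .$$

Near any $z_0\in\mathbb D$, write $f=(z-z_0)^kf_1$ with $f_1(z_0)\ne0$. Applying the last inequality to $f_1(z_0)$, we find $\lambda\in\mathcal F$ such that $|\langle f,\lambda\rangle|\ge\kappa_2\|f\|$ in a neighborhood of $z_0$.

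Put $r_0=0$ and $r_n=(\kappa_1/\kappa_2)^{1/n}$ for $n\ge1$. By compactness, there are finite sets $\mathcal F_n\subset\mathcal F$ such that
$$\max_{\lambda\in\mathcal F_n}|\langle f(z),\lambda\rangle|\ge\kappa_2\|f(z)\|\qquad(r_n\le|z|\le r_{n+1}).$$
Define
$$F(z)=\big(z^n\langle f(z),\lambda\rangle\big)_{n\ge0,\ \lambda\in\mathcal F_n}.$$
The coordinates tend to zero locally uniformly, so $F$ is holomorphic with values in $c_0$. By construction, $\kappa_1\|f(z)\|\le\|F(z)\|\le1$. Thus $(F,h)$ are data for the gauge
$$\varphi_1(r)=\varphi\big(\min(1,r/\kappa_1)\big).$$
The function $M_1$ associated with $\varphi_1$ satisfies $M_1(r)\le\kappa_1^{-2}M(\min(1,r/\kappa_1))$. Hence
$$\Lambda(\varphi_1)\le\kappa_1^{-2}\log(e/\kappa_1)\,\Lambda(\varphi).$$

Theorem A for $c_0$ gives $G\in H^\infty(\ell^1)$ with $\langle F,G\rangle=h$ and $\|G\|_\infty\le(2e^2+e)\Lambda(\varphi_1)$. The series
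$$g(z)=\sum_{n\ge0}\ \sum_{\lambda\in\mathcal F_n}z^nG_{n,\lambda}(z)\,\lambda$$
converges in $E'$ locally uniformly. It satisfies $\|g\|_\infty\le\|G\|_\infty$ and $\langle f,g\rangle=h$. Since $2e^2+e<18$, taking $\kappa_1$ close to $\kappa$ gives the stated bound. ∎

**Example.** Some Banach lattices fail the corona property. Split $\mathbb Z$ into infinite sets $A_1,A_2,\dots$, and let $E$ consist of the sequences for which
$$\|x\|_E=\sup_j|x_j|+\sup_k\Big(k\limsup_{j\in A_k,\ |j|\to\infty}|x_j|\Big)$$
is finite. Then $\|\mathbf 1_{A_k}\|_E=k+1$, while every finite truncation of $\mathbf 1_{A_k}$ has norm at most $1$. So $\kappa(E)=0$.
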